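# Hilbert–Kunz functions as class number growth: counterexamples to Greenberg's conjecture on $\mathbb Z_p^d$-extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greenberg conjectured that the exponent of $p$ in the class number of the $n$-th layer of a $\mathbb Z_p^d$-extension of a number field is eventually a polynomial in $p^n$ and $n$. We disprove this for every prime $p$ and every $d\ge2$. More generally, we show that the Hilbert–Kunz function of every finitely generated $\mathbb F_p[t_1,\dots,t_d]$-module occurs in the growth of class numbers.

## 1. Introduction

For a number field $J$, let $A(J)$ be its $p$-class group and write $|A(J)|=p^{e(J)}$. Let $A'(J)$ be the quotient of $A(J)$ by the classes of the primes above $p$. For a $\mathbb Z_p^d$-extension $L_\infty/L$ with group $\Gamma$, let $L_n$ be the fixed field of $\Gamma^{p^n}$.

**Conjecture** (Greenberg; see [CM, §7] and [Wa, Conjecture 1.1]). *There is a polynomial $\Phi\in\mathbb Q[x,y]$ of total degree at most $d$ such that $e(L_n)=\Phi(p^n,n)$ for all large $n$.*

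### Previous results

For $d=1$ this is Iwasawa's theorem [Iw1]. For $d\ge2$ the strongest general result is Monsky's refinement [Mo2] of the Cuoco–Monsky formula [CM]:
$$e(L_n)=(m_0p^n+l_0n+\alpha)\,p^{(d-1)n}+O(np^{(d-2)n}),\qquad m_0,l_0\in\mathbb Z,\ \alpha\in\mathbb R.\tag{1}$$
The conjecture would force $\alpha$ to be rational.

Wan [Wa] proved the conjecture for function fields, and suggested that it should also hold for number fields. Cuoco and Monsky expected it to fail, and showed that a module-theoretic version fails for $d=2$. What was missing was a way to produce such modules from number fields. For $d=1$, Ozaki [Oz] realized prescribed finite Iwasawa modules and prescribed $\mu$-invariants. To my knowledge, the conjecture has remained open for number fields for every $d\geq 2$.

### New results

Let $M$ be a finitely generated module over $S=\mathbb F_p[t_1,\dots,t_d]$, with $d\geq1$. Put
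$$M_n=M/(t_1^{p^n},\dots,t_d^{p^n})M,\qquad \mathrm{HK}_M(n)=\dim_{\mathbb F_p}M_n .$$
This is the Hilbert–Kunz function of $M$ at the origin [Mo1].

**Theorem A.**

1. *Let $p$ be odd. There is a $\mathbb Z_p^d$-extension $L_\infty/L$ of a number field such that*
$$A'(L_n)\cong M_n\quad\text{and}\quad e(L_n)=\mathrm{HK}_M(n)+1\qquad\text{for all }n\ge0 .$$
*Under a suitable isomorphism $\mathbb F_p[[\Gamma]]\cong\mathbb F_p[[t_1,\dots,t_d]]$, the Iwasawa module $\varprojlim A'(L_n)$ is the completion of $M$ at the origin.*
2. *In part 1 we can arrange that $L_\infty L^{\rm cyc}/L$ is a $\mathbb Z_p^{d+1}$-extension whose $n$-th layer also has $e=\mathrm{HK}_M(n)+1$. Here $L^{\rm cyc}$ is the cyclotomic $\mathbb Z_p$-extension.*
3. *Let $p=2$. There are a $\mathbb Z_2^d$-extension $L_\infty/L$ and a cyclic cubic extension $L^\sharp/L$ such that*
$$e(L_nL^\sharp)-e(L_n)=2\,\mathrm{HK}_M(n)\qquad\text{for all }n\ge0 .$$

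**Corollary B.** *Greenberg's conjecture is false for every $p$ and every $d\ge2$. For odd $p$ there are counterexamples with pseudo-null Iwasawa module. For odd $p$ and $d\ge3$ there are counterexamples containing the cyclotomic $\mathbb Z_p$-extension.*

For example, there is a $\mathbb Z_3^2$-extension with $e(L_n)=10\cdot3^n-8$ for even $n$ and $e(L_n)=10\cdot 3^n-20$ for odd $n$. Allowing periodic coefficients does not repair the conjecture.

**Corollary C.**

1. *There is a $\mathbb Z_5^4$-extension with $e(L_n)=\frac{168}{61}125^n-\frac{107}{61}3^n+1$ for all $n$.*
2. *For every $d\ge5$ there is a $\mathbb Z_2^d$-extension whose constant $\alpha$ in (1) is irrational. For every $d\ge8$ there is one for which $\alpha$ is transcendental.*

Corollary C uses Hilbert–Kunz computations of Han–Monsky [HM] and of Truong's recent preprint [Tr]. Theorem A and Corollary B do not depend on them.

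### Method

Our construction resembles one of Lei and Palvannan [LP], which builds on [BCG+]. They use local conditions to cut a global module down to rank one. Its quotient by two further local conditions is then an Iwasawa module supported in codimension two. They also find that primes away from $p$ contribute codimension two cycles lying in characteristic $p$.

This last observation suggests working at such primes, and we choose the local conditions so as to prescribe the module. Our conditions are imposed at tame primes that split completely in an anticyclotomic tower, as in Iwasawa's examples with $\mu>0$ [Iw2].

Chebotarev's theorem prescribes such a condition only to finite precision. We therefore cut down to rank one over the group ring of an auxiliary finite $p$-group. The equations of $M$ are stored exactly in the Galois action on the primes, and the remaining error is absorbed by a change of coordinates.

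Finally we pass from ray class groups to class groups by genus theory, making ramified primes generate the class group. This step is in the spirit of [Oz].

## 2. A permutation module that encodes $M$

The module $M$ has a presentation of degree at most one. Indeed, start with any finite presentation, and take as new generators the products of the old ones with all monomials up to a large degree. Add relations expressing each new generator as $t_i$ times an earlier one. Thus
$$M=\operatorname{coker}\big(B(t):S^{a'}\to S^a\big),\qquad B(t)=B_0+\sum_{i=1}^d t_iB_i,$$
where the $B_i$ are $a\times a'$ matrices over $\mathbb F_p$.

Let $U'=\mathbb F_p^a$ and $U''=\mathbb F_p^{a'}$ be spaces of row vectors. Put $U=U'\oplus U''$, and let $f_1,\dots,f_a$ be the standard basis of $U'$. The group $P=\langle b_1,\dots,b_d\rangle\cong(\mathbb Z/p)^d$ acts on $U$ on the right by
$$(u',u'')b_i=(u',u''+u'B_i).$$

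Put $m=p$ if $p$ is odd, and $m=4$ if $p=2$. Let $H=\langle h\rangle$ be cyclic of order $m$. Define
$$W=\Big\{\mathbf u=(u_j)\in U^{\mathbb Z/m}:\sum_j u_j=0\Big\},\qquad \Delta=W\rtimes(H\times P),$$
where $H$ shifts the coordinates and $P$ acts on each coordinate. The $p$-group $\Delta$ acts transitively on the right on $X=\mathbb Z/m\times U$ by
$$[j,u]\mathbf u=[j,u+u_j],\qquad [j,u]h=[j+1,u],\qquad [j,u]b_i=[j,ub_i].$$

Let $x_0=[0,0]$ and let $\Delta_0$ be its stabilizer. Put $\nu_h=1+h+\dots+h^{m-1}$. The submodule $I=x_0\nu_h\mathbb F_p[\Delta]$ of $\mathbb F_p[X]$ is spanned by the sums $\sum_j[j,u_j]$ with $\mathbf u\in W$. Since $p\mid m$, constant vectors lie in $W$. Hence
$$\sum_{x\in X}x\in I.\tag{2}$$

Let $V_0$ be the $\mathbb F_p$-space with generators $\langle j\rangle$, for $j\in\mathbb Z/m$, and the single relation $\sum_j\langle j\rangle=0$. We use its basis $\langle0\rangle,\dots,\langle m-2\rangle$.

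**Lemma 1.** *The map $[j,u]\mapsto\langle j\rangle+u$ identifies $V=\mathbb F_p[X]/I$ with the vector space $V_0\oplus U$. The subspace $U$ is a $\Delta$-submodule, on which $\Delta$ acts through the given action of $P$.*

*Proof.* The map is surjective and kills $I$. Let $f:X\to\mathbb F_p$ be a function killing $I$, and put $g_j(u)=f[j,u]-f[j,0]$. For distinct $i,j,l$ we have
$$g_i(u)+g_j(u')+g_l(-u-u')=0 .$$
Taking $u'=0$ gives $g_i(u)=-g_l(-u)$. Since $m\ge3$, all the $g_j$ are equal, and the displayed relation shows that they are additive. So $f$ factors through $V_0\oplus U$. The last assertion follows from $u=[j,u]-[j,0]$. ∎

Define
$$X_{\rm I}=\{[j,0]:1\le j\le m-2\}\cup\{[1,f_l-f_lB_0]:1\le l\le a\}.$$
The elements of $X_{\rm I}$ are linearly independent in $V$, and
$$V/\operatorname{span}(X_{\rm I})=\mathbb F_p\langle0\rangle\oplus U'',\qquad\text{with } f_l\mapsto f_lB_0.\tag{3}$$

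## 3. Base fields and $p$-units

Fix a complex conjugation $c$.

### 3.1. The fields

For odd $p$, choose a squarefree $a_0$ with $0<a_0<p$ such that $-a_0$ is a nonresidue modulo $p$. Put $k=k^\sharp=\mathbb Q(\sqrt{-a_0})$. Then $p$ is inert in $k$. The class number of $k$ is less than $p$, by Dirichlet's formula $(2-\chi(2))^{-1}\sum_{0<x<|\mathrm{disc}|/2}\chi(x)$ for discriminants below $-4$.

For $p=2$, put $k=\mathbb Q(\sqrt{-3})$ and $k^\sharp=k(\sqrt[3]2)$. Both fields have class number one and a single prime above $2$.

Put $C=\operatorname{Gal}(k^\sharp/k)$, and write $J^\sharp=Jk^\sharp$. For a $\mathbb Z_p[C]$-module $Y$, define $Y^\circ=Y$ if $p$ is odd. If $p=2$, let $Y^\circ$ be the direct summand killed by the norm of $C$. This is an exact functor.

Put $\kappa=\mathbb F_p[C]^\circ$. It is $\mathbb F_p$ for odd $p$. For $p=2$ it is $\mathbb F_4$, with $c$ acting nontrivially. In both cases fix $\theta\in\kappa$ with $\theta+\theta^c=1$. A reader interested only in odd $p$ can ignore the symbols $\sharp$ and $\circ$.

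Let $\mathcal M$ be the maximal pro-$p$ extension of $k$ unramified outside $p$. It is Galois over $\mathbb Q$.

**Lemma 2.** *Let $J$ be a finite extension of $k$ in $\mathcal M$. Each of $J$ and $J^\sharp$ has class number prime to $p$ and a unique prime $\mathfrak p$ above $p$. This prime is totally ramified in $\mathcal M/J$, respectively in $\mathcal M^\sharp/J^\sharp$. The group $\operatorname{Gal}(\mathcal M/J)$ is free pro-$p$ of rank $[J:k]+1$.*

*Proof.* For $k$ or $k^\sharp$, consider the Galois group of the maximal pro-$p$ extension unramified outside $p$. An inertia group at $\mathfrak p$ surjects onto its Frattini quotient, because the class number is prime to $p$. So the inertia group is the whole group. The same then holds for every open subgroup, which proves the assertions about $\mathfrak p$ and class numbers.

The group $\operatorname{Gal}(\mathcal M/k)$ has generator rank two. This follows from class field theory for odd $p$, and from the Kummer generators $-1,2$ for $p=2$. Its generator rank minus its relation rank is $1+r_2(k)=2$ by the Euler characteristic formula [NSW, Ch. X]. So it is free, and Schreier's formula gives the rank for $J$. ∎

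For odd $p$, let $F$ be a layer of the cyclotomic $\mathbb Z_p$-extension of $k$. For $p=2$, let $F=k(\zeta)$, where $\zeta$ is a root of unity of $2$-power order at least $4$. Then $F\subset\mathcal M$ is an abelian CM field, with real subfield $F^+$. Choose $F$ so large that
$$r:=[F:k]=[F^+:\mathbb Q]\ \ge\ 2d+\dim W .$$

### 3.2. The $p$-units

For finite $J/F$ in $\mathcal M$, put
$$E(J)=\big(\mathcal O_{J^\sharp}[1/p]^\times\otimes\mathbb F_p\big)^\circ,\qquad D(J)=\operatorname{Hom}(E(J),\mathbb F_p).$$

**Lemma 3.** *If $J_1/J$ is a finite Galois extension in $\mathcal M$, restriction identifies $D(J)$ with the coinvariants $D(J_1)_{\operatorname{Gal}(J_1/J)}$. If $J/F$ is Galois with group $\Pi$, then $D(J)$ is free of rank $r$ over $\kappa[\Pi]$. If moreover $J/F^+$ is Galois, then $D(J)$ has a basis fixed by $c$.*

*Proof.* By Kummer theory and Lemma 2, $E(J)=H^1(\mathcal O_{J^\sharp}[1/p],\mu_p)^\circ$. We have $\mu_p(J_1^\sharp)^\circ=0$. So inflation–restriction gives $E(J)=E(J_1)^{\operatorname{Gal}(J_1/J)}$, which is the first claim.

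Dirichlet's unit theorem gives $\dim_\kappa E(J)=[J:k]$. For $p=2$ the count is
$$\dim_{\mathbb F_2}E(J)=(3[J:k]+1)-([J:k]+1).$$
By Nakayama's lemma, $D(J)$ has $r$ generators over $\kappa[\Pi]$. Its dimension is $r|\Pi|$, so it is free.

The space $D(F)$ has a $\kappa$-basis fixed by $c$. For $p=2$ this is Galois descent. For odd $p$ it holds because the $p$-units of $F^+$ already span an $r$-dimensional subspace of $E(F)$. Lift this basis to $D(J)$ and replace each lift $z$ by $\theta z+c(\theta z)$. ∎

Let $w$ be a prime of $J^\sharp$ whose residue field $\mathbb F_w$ has order $\equiv1\pmod p$. A nonzero homomorphism $\mathbb F_w^\times\to\mathbb F_p$ defines a functional $y_w\in D(J)$, unique up to $\mathbb F_p^\times$.

Let $\Sigma$ be a finite set of primes of $J$, or of a subfield, with norms $\equiv1\pmod p$. Consider the maximal elementary abelian $p$-extension of $J^\sharp$ that is unramified outside $\Sigma$ and completely split at $\mathfrak p$. Let $Q_\Sigma(J)$ be the $\circ$-part of its Galois group. Class field theory and Lemma 2 give
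$$Q_\Sigma(J)=\operatorname{coker}\Big(E(J)\to\Big(\bigoplus_{w\mid\Sigma}\mathbb F_w^\times\otimes\mathbb F_p\Big)^{\!\circ}\Big).\tag{4}$$
Suppose the primes of $J$ above $\Sigma$ split completely in $J^\sharp$, and choose one $w$ above each. Then the dual of $Q_\Sigma(J)$ is the space of $\kappa$-linear relations among the $y_w$.

### 3.3. Prescribing functionals

**Lemma 4.** *Let $J/F$ be finite in $\mathcal M$ and Galois over $F^+$. Let $\varphi\in\operatorname{Gal}(J^\sharp/F^+)$ be nontrivial on $F$. Let $\varepsilon=\pm1$, and let $y\in D(J)$ satisfy $\varphi y=\varepsilon y$. Then there are infinitely many primes $w$ of $J^\sharp$ such that:*

- *$w$ is unramified over $F^+$, with Frobenius $\varphi$;*
- *the prime of $F^+$ below $w$ has norm $\equiv\varepsilon\pmod p$;*
- *$y_w=y$, for a suitable normalization.*

*Suppose in addition that $\varphi=c$. Let $R/J^\sharp$ be a finite elementary abelian $p$-extension, Galois over $F^+$, whose group $T$ satisfies $T=T^\circ$. If $p=2$, assume that $\mathfrak p$ splits completely in $R/J^\sharp$. Then the Frobenius of $w$ in $T$ can also be prescribed to be any element fixed by $c$.*

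*Proof.* The fields $J^\sharp$ and $F^+(\mu_p)$ are linearly disjoint over $F^+$. For odd $p$ this is because the ramification index of $p$ in $J$ is a power of $p$. Extend $\varphi$ to $J^\sharp(\mu_p)$ so that it acts on $\mu_p$ by $\varepsilon$. Its order is unchanged and even, say $2o$. Also $\varphi^2$ fixes $F^\sharp$, since $\operatorname{Gal}(F^\sharp/F^+)$ is $\mathbb Z/2$ or $S_3$.

Let $\widetilde J=J^\sharp(\mu_p,E(J)^{1/p})$, and put
$$Z=\operatorname{Gal}(\widetilde J/J^\sharp(\mu_p))=D(J)\otimes\mu_p.$$
We claim that every $z\in Z^\varphi$ is a norm for $\langle\varphi\rangle$. By Lemma 3, $Z$ is free over $\mathbb F_p[\langle\varphi^2\rangle]$. So $z=\sum_{i<o}\varphi^{2i}z'$ for some $z'$, and
$$\sum_{i<2o}\varphi^i(\theta z')=(1+\varphi)(\theta z)=z .$$

Any lift $\tilde\varphi$ of $\varphi$ to $\widetilde J$ has $\tilde\varphi^{2o}\in Z^\varphi$. Multiplying the lift by an element of $Z$ changes this power by the norm of that element. So we can arrange that $\tilde\varphi^{2o}=y\otimes\zeta_p$, where $\zeta_p$ generates $\mu_p$.

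Apply Chebotarev's theorem to $\tilde\varphi$. The Frobenius of the resulting prime $w$ in $\widetilde J/J^\sharp$ is $\tilde\varphi^{2o}$. Under Kummer duality this Frobenius is the $p$-th power residue symbol at $w$. Hence $y_w=y$.

For the last assertion, note that $R\cap\widetilde J=J^\sharp$. For odd $p$, the group $\operatorname{Gal}(J(\mu_p)/J)$ acts on $Z$ by a nontrivial character, so $\widetilde J/J$ has no nontrivial abelian $p$-subextension. For $p=2$, the intersection is unramified everywhere over $J^\sharp$, and Lemma 2 applies. Now repeat the argument with $Z\times T$ in place of $Z$. Here $o=1$, and every $\tau\in T^c$ equals $(1+c)(\theta\tau)$. ∎

## 4. The tower and the primes

### 4.1. The tower

Put $\mathcal G=\operatorname{Gal}(\mathcal M/F)$, a free pro-$p$ group of rank $r+1$.

**Lemma 5.** *There is $\varphi_0\in\operatorname{Gal}(\overline{\mathbb Q}/F^+)$, nontrivial on $F$, such that $g_0=\varphi_0^2|_{\mathcal M}$ is nontrivial in the Frattini quotient of $\mathcal G$.*

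*Proof.* For odd $p$, take $\varphi_0=cg$, where $g$ restricts to a generator of $\operatorname{Gal}(F^{\rm cyc}/F)$. Then $g_0$ also restricts to a generator.

For $p=2$, put $u=1-\zeta$. The real number $\sqrt{u\bar u}$ generates $\mathbb Q(\sqrt\zeta)^+$, which is not contained in $F$. Choose $\varphi_0$ nontrivial on both $F$ and $F^+(\sqrt{u\bar u})$. The product $\sqrt u\cdot\varphi_0(\sqrt u)$ is a square root of $u\bar u$, so $\varphi_0$ negates it. Hence $\varphi_0^2(\sqrt u)=-\sqrt u$. Finally, $F(\sqrt u)\subset\mathcal M$. ∎

The CM field $F$ has an anticyclotomic $\mathbb Z_p^r$-extension. So there is a surjection $\psi:\mathcal G\to\mathbb Z_p^{2d}$ with $\psi(cgc^{-1})=-\psi(g)$. Every $\varphi\in\operatorname{Gal}(\mathcal M/F^+)\setminus\mathcal G$ commutes with its own square, so
$$\psi(\varphi^2)=0.\tag{5}$$
We can therefore extend $g_0$ to a free basis $g_0,\dots,g_r$ of $\mathcal G$ such that $\psi$ sends $g_1,\dots,g_{2d}$ to the standard basis and kills the other $g_i$.

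Let $\Gamma=\mathbb Z_p^d$, written multiplicatively with basis $\gamma_1,\dots,\gamma_d$. Put $\Gamma_n=\Gamma/\Gamma^{p^n}$. Define a surjection $\mathcal G\to\Gamma\times\Delta$ by
$$g_0\mapsto h,\qquad g_i\mapsto\gamma_i,\qquad g_{d+i}\mapsto b_i\qquad(1\le i\le d),$$
sending the remaining $g_i$ to a spanning set of $W$. The induced map to $\Gamma\times P$ factors through $\psi$, so $c$ acts on this quotient by inversion.

Let $N_n/F$ be the extension with group $\Gamma_n\times\Delta$. Put $K_n=N_n^{\Delta_0}$ and $K=K_0$. Then $K_\infty/K$ is a $\mathbb Z_p^d$-extension with group $\Gamma$.

Let $\widehat N=N_1\cdot\varphi_0(N_1)$ be the Galois closure of $N_1$ over $F^+$, and let $\Pi=\operatorname{Gal}(\widehat N/F)$. Since $g_0$ commutes with $\varphi_0$, it has order exactly $m$ in $\Pi$.

Fix a $\kappa[\Pi]$-basis $z_1,\dots,z_r$ of $D(\widehat N)$ consisting of vectors fixed by $c$. By Lemma 3,
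$$D(K_n)=\mathbb F_p[X]\otimes_{\mathbb F_p[\Delta]}D(N_n),\qquad D(K)=\bigoplus_{j=1}^r\kappa[X]z_j .$$
The restriction map $D(N_n)\to D(K_n)$ is $y\mapsto x_0\otimes y$.

In $\kappa[\Pi]$ define
$$\xi=\theta\sum_{i=1}^d(g_{d+i}-1)(g_i-1),\qquad\eta=1+\xi+\xi^c .$$
Then $\eta$ is a unit fixed by $c$. Through $\kappa[\Delta]$ it acts invertibly on $(V/U)\otimes\kappa=V_0\otimes\kappa$. So there is $j_0$ such that $\langle j_0\rangle\eta$ has nonzero $\langle0\rangle$-coordinate. Put
$$X_{\rm II}=\{[j_0,0]\}\cup\{[j_0,f_l]:1\le l\le a\}.$$

### 4.2. The primes

We use Lemma 4 with $J=\widehat N$. All primes chosen below are taken to lie over distinct primes of $F^+$, none of them above $p$.

**Relation primes.** The module $\kappa[\Pi]z_r$ is stable under $\varphi_0$, which acts as a semilinear involution on its $g_0$-invariants. So these invariants are spanned over $\kappa$ by vectors $y$ with $\varphi_0y=\pm y$.

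The invariants equal $(1+g_0+\dots+g_0^{m-1})\kappa[\Pi]z_r$, so their image in $D(K)$ is $(I\otimes\kappa)z_r$. Choose vectors $y$ with $\varphi_0y=\pm y$ whose images form a basis of $(I\otimes\kappa)z_r$. For each of them choose a prime $w$ with Frobenius $\varphi_0$ and $y_w=y$. Let $\Sigma_{\rm rel}$ be the set of primes of $K$ below these $w$.

**Split primes.** Using $\varphi=c$ and $\varepsilon=1$, choose primes $w_0,w_1,\dots,w_r$ with
$$y_{w_0}=\eta z_r,\qquad y_{w_j}=z_j\quad(1\le j\le r).$$
We choose $w_1$ last, subject to Lemma 6 below. The primes of $F$ below the $w_j$ split completely in $\widehat N^\sharp$. For $x=x_0\delta\in X$, let $v_{j,x}$ be the prime of $K$ below $\delta(w_j|_{N_0})$. These primes are distinct, and the functional of $v_{j,x}$ is $x\otimes y_{w_j}$.

Define
$$\Sigma=\{v_{j,x}:1\le j<r,\ x\in X\}\ \cup\ \Sigma_{\rm rel}\ \cup\ \{v_{r,x}:x\in X_{\rm I}\}\ \cup\ \{v_{0,x}:x\in X_{\rm II}\}.$$
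Write $\Sigma_1=\{v_{1,x}:x\in X\}$ and $\Sigma_{\rm II}=\{v_{0,x}:x\in X_{\rm II}\}$. Note that $r\ge2$, so $\Sigma_1\subset\Sigma$.

**Lemma 6.** *The inertia groups above $\Sigma_{\rm II}$ generate $Q_\Sigma(K)$, and the inertia groups above $\Sigma_1$ are trivial. We can choose $w_1$ so that the Frobenius elements above $\Sigma_1$ generate $Q_\Sigma(K)$.*

*Proof.* The functionals of the primes in $\Sigma\setminus\Sigma_{\rm II}$ are linearly independent in $D(K)$. By (4), this gives the first assertion.

The functionals of $\Sigma\setminus\Sigma_1$ lie in $\bigoplus_{j\ge2}\kappa[X]z_j$, while those of $\Sigma_1$ form a basis of $\kappa[X]z_1$. Hence $Q_\Sigma(K)=Q_{\Sigma\setminus\Sigma_1}(K)$. In particular, the extension $R_0/K^\sharp$ with this group is unramified at $\Sigma_1$ and is determined before $w_1$ is chosen.

Let $R$ be the Galois closure of $R_0\widehat N^\sharp$ over $F^+$. It satisfies the hypotheses of Lemma 4. Let $\tau$ generate the inertia group of $w_0$ in $T=\operatorname{Gal}(R/\widehat N^\sharp)$. The Frobenius $c$ of $w_0$ acts on tame inertia by the norm of the prime of $F^+$ below $w_0$. This norm is $1$ modulo $p$, so $c$ fixes $\tau$. Choose $w_1$ with Frobenius $\tau$ in $T$.

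For every $\delta\in\operatorname{Gal}(\widehat N^\sharp/F)$, the Frobenius of $\delta w_1$ now generates the inertia group of $\delta w_0$ in $T$. Both primes are unramified and of degree one over $K^\sharp$. So the same relation holds in $\operatorname{Gal}(R_0/K^\sharp)$ for the primes below them. The first assertion finishes the proof. ∎

## 5. Computing the ray class groups

Let $\Omega=\kappa[[\Gamma]]$, with maximal ideal $\mathfrak m$, and let $\Omega_n=\kappa[\Gamma_n]$. The kernel of $\Omega\to\Omega_n$ is generated by the $p^n$-th powers of any set of generators of $\mathfrak m$.

**Proposition 7.** *There is a ring isomorphism $\Omega\cong\kappa[[t_1,\dots,t_d]]$ under which $Q_\Sigma(K_n)\cong\kappa\otimes_{\mathbb F_p}M_n$ for all $n\ge0$.*

*Proof.* By Lemma 3, $D_\infty=\varprojlim D(N_n)$ is free of rank $r$ over $\Omega[\Delta]$.

*Lifting the functionals.* Extend each chosen prime $w$ to $\overline{\mathbb Q}$. By (5), its Frobenius over $F$ has trivial component in $\Gamma$. Its component in $C$ is also trivial. So every prime of $\Sigma$ splits completely in $K_\infty^\sharp$.

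The residue field of $w$ is the same in $K$, in $\widehat N^\sharp$, and in every $N_n^\sharp$. This is clear for the $w_j$. For a relation prime, all these residue fields have degree $m$ over that of $F$, because $H\cap\Delta_0=1$ and $g_0$ has order $m$ in $\Pi$.

Thus each $w$ defines an element $\tilde y_w\in D_\infty$ that agrees with $y_w$ on $E(N_1)$. Write $\tilde y_j$ for $\tilde y_{w_j}$. By Nakayama's lemma, $\tilde y_1,\dots,\tilde y_r$ is a basis of $D_\infty$. Sending each prime of $\Sigma$ to its functional gives a map
$$\lambda:\Omega^\Sigma\longrightarrow\mathbb F_p[X]\otimes_{\mathbb F_p[\Delta]}D_\infty=\bigoplus_{j=1}^r\Omega[X]\tilde y_j .$$
By (4), $Q_\Sigma(K_n)$ is dual to the kernel of $\lambda_n=\lambda\otimes_\Omega\Omega_n$.

Suppose some basis vectors of the source map to a basis of a direct summand of the target. Then we may delete them and divide the target by that summand, without changing any $\ker\lambda_n$. We do this four times.

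*Step 1.* The primes $v_{j,x}$ with $1\le j<r$ give a basis of the first $r-1$ summands. The remaining target is $\Omega[X]$.

*Step 2.* Let $w$ be a relation prime. Its Frobenius $h$ over $F$ acts on $\mathbb F_w^\times\otimes\mathbb F_p$ by $\varepsilon^2=1$. So $h\tilde y_w=\tilde y_w$, and freeness gives $\tilde y_w\in\nu_hD_\infty$. Hence the image of $x_0\otimes\tilde y_w$ in $\Omega[X]$ lies in $I\otimes\Omega$.

By the choice of $\Sigma_{\rm rel}$, these images reduce modulo $\mathfrak m$ to a basis of $I\otimes\kappa$. So they form a basis of $I\otimes\Omega$. The remaining target is $V\otimes\Omega$.

*Step 3.* For $x\in X_{\rm I}$, the prime $v_{r,x}$ maps to $x$. By (3), the remaining target is $\Omega\langle0\rangle\oplus(U''\otimes\Omega)$.

*Step 4.* Let $\tilde\eta\in\Omega[\Delta]$ be the coefficient of $\tilde y_r$ in $\tilde y_0$. It has the same image as $\eta$ in $\Omega_1[\Delta]$. For $x\in X_{\rm II}$, the prime $v_{0,x}$ maps to $x\tilde\eta$. Subtract the basis vector of $[j_0,0]$ from the others. The images become
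$$[j_0,0]\tilde\eta,\qquad f_1\tilde\eta,\ \dots,\ f_a\tilde\eta .$$
The first has unit $\langle0\rangle$-coordinate, by the choice of $j_0$. The others lie in $U''\otimes\Omega$, by Lemma 1. We delete the first, and the remaining target is $U''\otimes\Omega$.

*The remaining matrix.* All products $(b_i-1)(b_j-1)$ kill $U$. Modulo these products, write the image of $\tilde\eta$ in $\Omega[P]$ as $\eta_0+\sum_i\eta_i(b_i-1)$. The image of $\eta$ in $\Omega_1[P]$ is
$$1+\sum_i\Big(\theta(b_i-1)(\gamma_i-1)+\theta^c(b_i^{-1}-1)(\gamma_i^{-1}-1)\Big).$$
The kernel of $\Omega\to\Omega_1$ lies in $\mathfrak m^2$. Therefore
$$\eta_0\equiv1,\qquad\eta_i\equiv\gamma_i-1\pmod{\mathfrak m^2}.$$
So the elements $s_i=\eta_i/\eta_0$ generate $\mathfrak m$, and
$$\Omega=\kappa[[s_1,\dots,s_d]],\qquad\Omega_n=\Omega/(s_1^{p^n},\dots,s_d^{p^n}).$$

By (3), the image of $f_l\tilde\eta$ in $U''\otimes\Omega$ is exactly
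$$\eta_0f_lB_0+\sum_i\eta_if_lB_i=\eta_0\,f_lB(s).$$
Hence, with $t_i$ acting as $s_i$,
$$\ker\lambda_n\cong\{u\in\Omega_n^a:uB(s)=0\}=\operatorname{Hom}_{\Omega_n}(\Omega_n\otimes_SM,\Omega_n).$$
The group algebra $\Omega_n$ is self-dual. So the dual of this kernel is $\Omega_n\otimes_SM=\kappa\otimes M_n$, with the action twisted by inversion on $C\times\Gamma$. This twist is an automorphism of $\Omega$ independent of $n$. ∎

## 6. From ray class groups to class groups

Put $\mathcal K=K_\infty K^{\rm cyc}\subset\mathcal M$. The group $\operatorname{Gal}(\mathcal K/K)$ is abelian, with at most $d+1$ generators.

**Lemma 8.** *There is a cyclic extension $L/K$ of degree $p$, ramified exactly at $\Sigma\cup\{\mathfrak p\}$, such that $\mathfrak p$ is totally ramified in $L\mathcal K/K$.*

*Proof.* Let $\mathcal U$ be the unit group of $K_{\mathfrak p}$, and let $r_2=[K:k]$. Put $\delta=0$ for odd $p$ and $\delta=1$ for $p=2$. Consider the map
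$$\mathcal O_K^\times\otimes\mathbb F_p\to\mathcal U\otimes\mathbb F_p.$$
Its source has dimension $r_2-1+\delta$ and its target has dimension $2r_2+\delta$. By class field theory and Lemma 2, its cokernel has dimension $r_2+1$. So the map is injective.

Thus every homomorphism $\prod_{v\in\Sigma}\mathbb F_v^\times\to\mathbb F_p$ extends to a homomorphism on $\mathcal U\times\prod_{v\in\Sigma}\mathbb F_v^\times$ that kills the global units. The class number of $K$ is prime to $p$. We therefore obtain a Galois character $\chi$ of order $p$, ramified at every prime of $\Sigma$ and unramified outside $\Sigma\cup\{\mathfrak p\}$.

The $\mathbb F_p$-valued characters of $\operatorname{Gal}(\mathcal M/K)$ restrict injectively to $\mathcal U$. They form a space of dimension $r_2+1>d+1$. After adding one of them to $\chi$, we may assume that $\chi|_{\mathcal U}$ does not come from $\operatorname{Gal}(\mathcal K/K)$. Let $L$ be the field cut out by $\chi$. Then every character of order $p$ of $\operatorname{Gal}(L\mathcal K/K)$ is ramified at $\mathfrak p$, so $\mathfrak p$ is totally ramified. ∎

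Put $G=\operatorname{Gal}(L/K)$ and $L_n=LK_n$. Since $L\cap\mathcal M=K$, the extension $L_\infty/L$ has group $\Gamma$ and layers $L_n$.

**Lemma 9.** *Let $K\subset K'\subset K''\subset\mathcal K$ be finite extensions, and put $L''=LK''$. Restriction of Galois automorphisms induces an isomorphism*
$$\big(A'(L''^\sharp)^\circ\big)_{\operatorname{Gal}(L''/K')}\cong Q_\Sigma(K').$$
*Consequently $Q_\Sigma(K'')_{\operatorname{Gal}(K''/K')}\cong Q_\Sigma(K')$.*

*Proof.* Let $\mathcal H/L''^\sharp$ be the class field with group $A'=A'(L''^\sharp)$. A decomposition group $\mathcal D$ at $\mathfrak p$ in $\operatorname{Gal}(\mathcal H/K'^\sharp)$ maps isomorphically onto $\operatorname{Gal}(L''/K')$. So $\operatorname{Gal}(\mathcal H/K'^\sharp)=A'\rtimes\mathcal D$. The largest subextension in which $\mathfrak p$ splits completely therefore has group $A'_{\mathcal D}$.

This subextension is abelian and unramified outside $\Sigma$, and its inertia groups have order at most $p$. They generate its Galois group by Lemma 2, so it is elementary abelian.

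Conversely, take an elementary abelian $p$-extension of $K'^\sharp$ that is unramified outside $\Sigma$ and split at $\mathfrak p$. By Abhyankar's lemma it becomes unramified over $L''^\sharp$, so it lies in $\mathcal H$. Taking $\circ$-parts gives the first assertion. The second follows by comparing with the case $K'=K''$. ∎

**Proposition 10.** *Let $K''/K$ be a finite extension in $\mathcal K$ in which the primes of $\Sigma_1$ split completely. Put $L''=LK''$. Then*
$$A'(L''^\sharp)^\circ\cong Q_\Sigma(K'').$$
*If $p$ is odd, then also $|A(L'')|=p\,|A'(L'')|$.*

*Proof.* The primes of $L''^\sharp$ above $\Sigma_1$ have residue degree one over $K^\sharp$. So their classes map to the corresponding Frobenius elements in $Q_\Sigma(K)$. These generate $Q_\Sigma(K)$ by Lemma 6.

By Lemma 9 with $K'=K$ and Nakayama's lemma, the $\circ$-components of these classes generate $A'(L''^\sharp)^\circ$. Each of these primes is ramified over $K''^\sharp$, so it is fixed by $G$. Hence $G$ acts trivially on $A'(L''^\sharp)^\circ$. Lemma 9 with $K'=K''$ now gives the first assertion.

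Let $p$ be odd. The kernel of $A(L'')\to A'(L'')$ is generated by the class of the prime $\mathfrak P$ above $p$. The ideal $\mathfrak P^p$ comes from $K''$, whose class number is prime to $p$. So the kernel has order at most $p$. We show that it is nontrivial.

Let $\mathrm{val}\in D(K)$ be the valuation at $\mathfrak p$, reduced modulo $p$. Since $K/F$ is totally ramified at $\mathfrak p$, we have $\mathrm{val}=\mathrm{val}_F\circ\mathrm{Norm}_{K/F}$. Thus
$$\mathrm{val}=\Big(\sum_{x\in X}x\Big)\otimes z$$
for any $z\in D(N_0)$ extending $\mathrm{val}_F$. By (2), $\mathrm{val}$ lies in $\bigoplus_jIz_j$. This space is contained in the span of the functionals of $\Sigma$.

So some homomorphism $\prod_{v\in\Sigma}\mathbb F_v^\times\to\mathbb F_p$ agrees with $\mathrm{val}$ on $p$-units. It kills the units of $K$. It does not kill a generator of a principal power of $\mathfrak p$ with exponent prime to $p$. It therefore defines a cyclic extension of $K$ of degree $p$, unramified outside $\Sigma$, in which $\mathfrak p$ is inert.

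Its compositum with $L''$ is unramified over $L''$ by Abhyankar's lemma. The prime $\mathfrak P$ is inert in this compositum, because $L''/K$ is totally ramified at $\mathfrak p$. So the class of $\mathfrak P$ is nontrivial. ∎

**Proof of Theorem A, parts 1 and 3.** Apply Propositions 7 and 10 with $K''=K_n$. They give
$$A'(L_n^\sharp)^\circ\cong\kappa\otimes M_n.$$

For odd $p$, this yields $A'(L_n)\cong M_n$ and $e(L_n)=\mathrm{HK}_M(n)+1$. By Lemma 9, an $\Omega$-isomorphism $A'(L_{n+1})\cong M_{n+1}$ induces one at level $n$. These isomorphisms form an inverse system of nonempty finite sets, so a compatible family exists. This identifies the Iwasawa module.

For $p=2$, we have $A(L_n^\sharp)\cong A(L_n)\oplus A(L_n^\sharp)^\circ$. The unique prime above $2$ is fixed by $C$, so
$$A(L_n^\sharp)^\circ=A'(L_n^\sharp)^\circ\cong\mathbb F_4\otimes M_n .$$
This proves part 3. ∎

## 7. Adding the cyclotomic variable

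**Proof of Theorem A, part 2.** Let $p$ be odd, and let $F^{(i)}$ be the layers of $F^{\rm cyc}/F$. We refine the choices in §4.

First, multiply $g_1,\dots,g_r$ by $p$-adic powers of $g_0$ so that they act trivially on $F^{\rm cyc}$. This does not change their images under $\psi$. The quotient $\mathcal G\to H$ then cuts out $F^{(1)}$, so $F^{(1)}\subset K$. On the other hand $F^{(2)}\not\subset\widehat N$, since $g_0$ has order $p$ in $\Pi$.

Second, choose $w_0$ inert in $\widehat NF^{(2)}/\widehat N$. The last part of Lemma 4 allows this, since $c$ acts trivially on the group of this extension.

Third, choose $w_1$ split in $\widehat NF^{(2)}/\widehat N$. To do so, replace $R$ by $RF^{(2)}$ in the proof of Lemma 6. The two conditions on $w_1$ are independent, because $\mathfrak p$ splits in $R/\widehat N$ and ramifies in $\widehat NF^{(2)}/\widehat N$.

The primes of $\Sigma_{\rm II}$ are now inert in $K^{\rm cyc}/K$ and split completely in $K_\infty/K$. Hence $\operatorname{Gal}(\mathcal K/K)=\Gamma\times\mathbb Z_p$.

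Let $K''=K_nF^{(2)}$, the first layer of $K_nK^{\rm cyc}/K_n$. By Lemmas 6 and 9 and Nakayama's lemma, the inertia groups above $\Sigma_{\rm II}$ generate $Q_\Sigma(K'')$. The group $\operatorname{Gal}(K''/K_n)$ is generated by the Frobenius of each of these primes, whose norm is $1$ modulo $p$. So it acts trivially on each of these inertia groups, and hence on $Q_\Sigma(K'')$. Lemma 9 gives $Q_\Sigma(K'')\cong Q_\Sigma(K_n)$.

The primes of $\Sigma_1$ split completely in $K''$. Proposition 10 therefore gives $e(LK'')=e(L_n)$.

Fukuda's theorem [Fu] states that if all ramified primes in a $\mathbb Z_p$-extension are totally ramified, and the base and the first layer have the same $p$-class number, then all layers have that $p$-class number. Applying it to $L_nK^{\rm cyc}/L_n$ finishes the proof. ∎

## 8. Proofs of the corollaries

**Proof of Corollary B.** We use a binomial curve, a classical source of periodic Hilbert–Kunz functions (compare [Mo1]). Put $\ell=p^2+1$ and $M=S/(t_1^\ell-t_2^\ell)$.

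Write $p^n=j\ell+\varrho$ with $0<\varrho<\ell$. In $\mathbb F_p[x,y]/(x^\ell-y^\ell)$, the element $x$ is a nonzerodivisor of colength $\ell$, and
$$(x^{p^n},y^{p^n})=x^{j\ell}(x^\varrho,y^\varrho).$$
This ideal therefore has colength $j\ell^2+\varrho^2=\ell p^n-\varrho(\ell-\varrho)$. Since $p^2\equiv-1\pmod\ell$, we obtain
$$\mathrm{HK}_M(n)=p^{(d-2)n}\big((p^2+1)p^n-\delta_n\big),\qquad \delta_n=\begin{cases}p^2&n\text{ even},\\ p^3-p^2+p&n\text{ odd}.\end{cases}$$

The two values of $\delta_n$ differ by $p(p-1)^2\neq0$. A nonzero polynomial cannot vanish at $(p^n,n)$ for infinitely many $n$. So no polynomial in $p^n$ and $n$ agrees with $\mathrm{HK}_M(n)$ for all large $n$.

For odd $p$, Theorem A(1) gives a counterexample. Its module $\varprojlim A'(L_n)$ has the form $\mathbb Z_p[[\Gamma]]/(p,f)$ with $p\nmid f$, so it is pseudo-null. The same holds for $\varprojlim A(L_n)$, which is an extension of it by a group of order at most $p$.

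For odd $p$ and $d\ge3$, Theorem A(2) with $d-1$ variables gives a counterexample containing the cyclotomic extension.

For $p=2$, the two towers of Theorem A(3) cannot both satisfy the conjecture, since the difference of their exponents is $2\,\mathrm{HK}_M(n)$. ∎

**Proof of Corollary C.** Han and Monsky [HM] proved that $\mathbb F_5[t_1,\dots,t_4]/(t_1^4+\dots+t_4^4)$ has Hilbert–Kunz function $\frac{168}{61}125^n-\frac{107}{61}3^n$. Part 1 follows from Theorem A(1).

For part 2, put $g(x,y,z)=x^3+y^3+xyz$. For a hypersurface ring $M$ in $d$ variables, write $e_{\rm HK}=\lim \mathrm{HK}_M(n)/p^{(d-1)n}$. Truong [Tr], settling a conjecture of Monsky, proves the following over $\mathbb F_2$:

- The hypersurface $uv+g(x,y,z)=0$, in five variables, has $e_{\rm HK}=\frac43+\frac5{14\sqrt7}$.
- The hypersurface $uv+g(x,y,z)+g(x',y',z')=0$, in eight variables, has transcendental $e_{\rm HK}$.

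Adjoining unused variables does not change $e_{\rm HK}$. Apply Theorem A(3) to these rings. Both resulting towers satisfy (1), so their constants $\alpha$ differ by $2e_{\rm HK}$. Hence at least one of the two constants is irrational in the first case, and at least one is transcendental in the second. ∎

**Scope.** For $p=2$ the argument does not determine which of the two towers is the counterexample. Our towers are also proper subextensions of the compositum of all $\mathbb Z_p$-extensions of the base field. We make no claim about growth in that full compositum.

## References

[BCG+] F. Bleher, T. Chinburg, R. Greenberg, M. Kakde, G. Pappas, R. Sharifi, M. Taylor, *Higher Chern classes in Iwasawa theory*, Amer. J. Math. 142 (2020).

[CM] A. Cuoco, P. Monsky, *Class numbers in $\mathbb Z_p^d$-extensions*, Math. Ann. 255 (1981).

[Fu] T. Fukuda, *Remarks on $\mathbb Z_p$-extensions of number fields*, Proc. Japan Acad. Ser. A 70 (1994).

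[HM] C. Han, P. Monsky, *Some surprising Hilbert–Kunz functions*, Math. Z. 214 (1993), 119–135.

[Iw1] K. Iwasawa, *On $\Gamma$-extensions of algebraic number fields*, Bull. Amer. Math. Soc. 65 (1959).

[Iw2] K. Iwasawa, *On the $\mu$-invariants of $\mathbb Z_\ell$-extensions*, in Number Theory, Algebraic Geometry and Commutative Algebra, Kinokuniya, 1973.

[LP] A. Lei, B. Palvannan, *Codimension two cycles in Iwasawa theory and elliptic curves with supersingular reduction*, Forum Math. Sigma 7 (2019).

[Mo1] P. Monsky, *The Hilbert–Kunz function*, Math. Ann. 263 (1983), 43–49.

[Mo2] P. Monsky, *Fine estimates for the growth of $e_n$ in $\mathbb Z_p^d$-extensions*, Adv. Stud. Pure Math. 17 (1989).

[NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.

[Oz] M. Ozaki, *Construction of $\mathbb Z_p$-extensions with prescribed Iwasawa modules*, J. Math. Soc. Japan 56 (2004), 787–801.

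[Tr] H. L. Truong, *Monsky's nodal cubic and the arithmetic of Frobenius invariants*, arXiv:2611.30790 (2026).

[Wa] D. Wan, *Class numbers and $p$-ranks in $\mathbb Z_p^d$-towers*, J. Number Theory (2019); arXiv:1712.02906.
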